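\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\K{{\mathcal K}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Optimal bi-Lipschitz constant, finite total $Q$-curvature and monotone quasiconformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g=e^{2w}|dx|^2$ be a complete normal metric on $\R^n$, and let $a<1$ and $b$ be the normalized integrals of the positive and negative parts of its $Q$-curvature. We construct a convex function whose gradient maps $(\R^n,g)$ onto Euclidean space with bi-Lipschitz distortion at most $\frac{1+b}{1-a}e^{\pi^2b^2/16}$, in every dimension. For small $b$ we remove the exponential factor, and so obtain the constant found by Bonk and Lang for surfaces. This determines the least distortion of every such metric with $Q\geq0$, and of every such metric with $Q\leq 0$ and small total curvature. We also show that gradient maps cannot reach the Bonk--Lang constant when $b>0$, and that exponential growth in $b$ is unavoidable for monotone maps. The main step is to average one-dimensional solutions over random projections.
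\end{abstract}

\section{Introduction}

On a complete open surface with integrable Gaussian curvature $K$, the theorems of Cohn-Vossen \cite{CV}, Huber \cite{Hu} and Finn \cite{Finn} bound the total curvature by $2\pi\chi$ and express the defect through the isoperimetric ratios of the ends. If the surface is a plane, curvature integrals control the whole metric. Call $\Lip(f)\Lip(f^{-1})$ the \emph{distortion} of a homeomorphism $f$ between metric spaces, and put $a=\frac1{2\pi}\int K^+dv$, $b=\frac1{2\pi}\int K^-dv$. Bonk and Lang \cite{BL} proved that if $a<1$, the surface can be mapped onto $\R^2$ with distortion at most
\begin{equation}\label{BL}
\frac{1+b}{1-a}.
\end{equation}

Chang, Qing and Yang \cite{CQY} showed that in dimension four the results of Cohn-Vossen and Finn hold with $K$ replaced by the $Q$-curvature. For $g=e^{2w}|dx|^2$ on $\R^4$ this curvature satisfies $\Delta^2w=2Qe^{4w}$, and we put $\mu=\frac1{4\pi^2}Q\,dv_g$. In dimension $n$ the corresponding measure is $\mu=\frac{2}{(n-1)!|S^n|}(-\Delta)^{n/2}w\,dx$. A metric with $|\mu|(\R^n)<\infty$ is called \emph{normal} if
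\begin{equation}\label{w}
w(x)=\int_{\R^n}\log\frac{|y|}{|x-y|}\,d\mu(y)+C.
\end{equation}
Throughout the paper $n\geq2$ is even or odd, $g=e^{2w}|dx|^2$ is complete, and $w$ is given by (\ref{w}) for a finite signed measure $\mu$ with locally bounded density. In particular $w$ is continuous. We write
$$a=\mu^+(\R^n),\qquad b=\mu^-(\R^n),\qquad \alpha=a-b .$$

Bonk, Heinonen and Saksman \cite{BHS} used quasiconformal flows to prove that if $a+b$ is below a small dimensional constant, then $e^{nw}$ is comparable to the Jacobian of a quasiconformal map. This map is bi-Lipschitz from $(\R^n,g)$ to $\R^n$. Wang \cite{W1} reached the same conclusion under the condition $\alpha<1$, with a constant that depends on the manifold, and deduced the isoperimetric inequality. In \cite{W2} she bounded the isoperimetric constant in terms of $n,a,b$ when $a<1$. Recently Li and Xu \cite{LX} found the sharp isoperimetric constant when $Q\geq0$.

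In this paper we ask for the best constant in the parametrization itself, with (\ref{BL}) as the model. Let $\gamma$ be Euler's constant, and set
$$\Lambda(b)=\frac{2^be^{\gamma b/2}}{\sqrt\pi}\,\Gamma\Big(\frac{1+b}2\Big)\leq e^{\pi^2b^2/16},\qquad
\Lambda=\min\big\{\Lambda(b),(4n+12)^{b/2}\big\}.$$
The main result is the following.

\begin{theorem}\label{main}
Suppose $a<1$. Then there is a convex function $\Phi\in C^{1,1}_{loc}(\R^n)$ such that
\begin{equation}\label{hess}
(1-a)\,e^wI\leq D^2\Phi\leq(1+b)\Lambda\, e^wI\qquad\mbox{a.e.}
\end{equation}
The map $f=\nabla\Phi$ is a quasiconformal homeomorphism of $\R^n$. It satisfies $(1-a)^ne^{nw}\leq J_f\leq(1+b)^n\Lambda^ne^{nw}$ a.e., and
$$(1-a)\,d_g(x,y)\leq|f(x)-f(y)|\leq(1+b)\Lambda\,d_g(x,y).$$
If $Q\geq0$, then $b=0$, $\Lambda=1$, and moreover $(1-\alpha)e^{nw}\leq J_f\leq e^{nw}$ a.e.
\end{theorem}

For small $b$ the factor $\Lambda$ can be removed, at the price of giving up the convex potential.

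\begin{theorem}\label{exact}
For every $a_1\in[0,1)$ there is $b_1=b_1(a_1)>0$, independent of $n$, with the following property. If $a\leq a_1$ and $b\leq b_1$, there is a quasiconformal homeomorphism $f$ of $\R^n$ such that, almost everywhere,
$$\xi\cdot Df\,\xi\geq(1-a)e^w|\xi|^2\quad\mbox{for all }\xi\in\R^n,\qquad \|Df\|\leq(1+b)e^w .$$
In particular $f:(\R^n,g)\to\R^n$ has distortion at most $(1+b)/(1-a)$.
\end{theorem}

When $Q$ has one sign, these bounds are optimal for each individual metric.

\begin{corollary}\label{least}
Let $\mathcal D(g)$ be the least distortion of a homeomorphism from $(\R^n,g)$ onto Euclidean $\R^n$.
\begin{itemize}
\item[i)] If $Q\geq0$ and $\alpha<1$, then $\mathcal D(g)=1/(1-\alpha)$.
\item[ii)] If $Q\leq0$ and $|\alpha|\leq b_1(0)$, then $\mathcal D(g)=1+|\alpha|$.
\end{itemize}
\end{corollary}

Theorem \ref{main} also strengthens the main theorem of \cite{W1} under its original hypothesis.

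\begin{corollary}\label{wang}
If $\alpha<1$, with no condition on $a$, there are a convex function $\Phi$ and a constant $C=C(g)$ such that $C^{-1}e^wI\leq D^2\Phi\leq Ce^wI$ a.e. Thus $e^{nw}$ is comparable to the Jacobian of a quasiconformal map with a convex potential.
\end{corollary}

The next result shows that the factor $\Lambda$ in Theorem \ref{main} and the restriction on $b$ in Theorem \ref{exact} cannot be dropped.

\begin{theorem}\label{obstr}
Let $n\geq2$ and $b>0$.
\begin{itemize}
\item[i)] For each $a\in[0,1)$ there is a smooth complete normal metric with masses $a,b$ for which no function $\Phi$ satisfies $(1-a)e^wI\leq D^2\Phi\leq(1+b)e^wI$.
\item[ii)] There is a smooth complete normal metric with masses $0,b$ such that $D\geq\frac1{10}e^{b/30}$ whenever a locally Lipschitz map $f$ satisfies $\xi\cdot Df\,\xi\geq e^w|\xi|^2$ and $\|Df\|\leq De^w$ a.e.
\end{itemize}
\end{theorem}

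\begin{remark}
Let $D_n(a,b)$ be the best ratio of the two constants in (\ref{hess}) over all metrics with masses at most $a$ and $b$. Theorems \ref{main} and \ref{obstr} give
$$\max\Big\{\frac{1+b}{1-a},\frac{e^{b/30}}{10}\Big\}\leq D_n(a,b)\leq\frac{1+b}{1-a}\,\Lambda .$$
So $\log D_n(a,b)$ is comparable to $b+\log\frac1{1-a}$, with constants depending only on $n$. For arbitrary homeomorphisms and $n\geq3$, we do not know whether the bound (\ref{BL}) holds for all $b$. Theorem \ref{obstr} shows that a proof would need maps that are not monotone.
\end{remark}

\begin{remark}
If $Q\geq0$, Theorem \ref{main} gives $|\partial f(\Omega)|\leq|\partial\Omega|_g$ and $|f(\Omega)|\geq(1-\alpha)|\Omega|_g$ for every smooth bounded domain $\Omega$. The Euclidean isoperimetric inequality for $f(\Omega)$ then yields the sharp inequality of \cite{LX},
$$|\partial\Omega|_g^{\frac n{n-1}}\geq n^{\frac n{n-1}}|B(0,1)|^{\frac1{n-1}}(1-\alpha)\,|\Omega|_g .$$
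\end{remark}

Two earlier ideas enter the construction. Kovalev and Maldonado \cite{KM} (see also \cite{KMW}) superposed convex potentials to obtain quasiconformal maps whose derivative is comparable to a Riesz potential. Measures on the space of hyperplanes were used by Busemann \cite{Bu} to construct projective metrics, and by Kovalev \cite{Ko} to construct monotone quasiconformal maps. Here a hyperplane is given the weight of the projection of $\mu$ to its normal line.

The paper is organized as follows. Section 2 contains the facts we need about monotone maps, and a reduction to weights with a single pole. Theorem \ref{main} and Corollary \ref{wang} are proved in section 3, and Theorem \ref{exact} in section 4. Section 5 contains the lower bounds.

\section{Monotone quasiconformal maps}

We write $(u\otimes v)\xi=(v\cdot\xi)u$, and $\|\cdot\|$ for the operator norm. A locally integrable $n\times n$ matrix field $A$ on $\R^n$ is called \emph{closed} if $\partial_kA_{ij}=\partial_jA_{ik}$ in the sense of distributions. Equivalently, $A=Df$ for some $f\in W^{1,1}_{loc}$. Closedness is a linear condition, so it is preserved by averages and weak limits.

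\begin{lemma}\label{bilip}
Let $A$ be closed, with $\xi\cdot A\xi\geq me^w|\xi|^2$ and $\|A\|\leq Me^w$ a.e., where $m>0$. Then $A=Df$ for an $(M/m)$-quasiconformal homeomorphism $f$ of $\R^n$ with $m^ne^{nw}\leq J_f\leq M^ne^{nw}$ and
$$m\,d_g(x,y)\leq|f(x)-f(y)|\leq M\,d_g(x,y).$$
If $A$ is symmetric, $f$ is the gradient of a convex function.
\end{lemma}

\begin{proof}
The primitive $f$ is locally Lipschitz. We mollify, integrate along curves, and use the continuity of $w$. This gives $|f(x)-f(y)|\leq Md_g(x,y)$ and
\begin{equation}\label{seg}
(f(y)-f(x))\cdot\frac{y-x}{|y-x|}\geq m\int_{[x,y]}e^wds\geq m\,d_g(x,y).
\end{equation}
So $f$ is injective, and it is proper because $g$ is complete. By invariance of domain it is a homeomorphism onto $\R^n$. The two distance bounds show that its dilatation is at most $M/m$ at each point. The singular values of $A$ lie in $[me^w,Me^w]$, and $\det A>0$ since the symmetric part of $A$ is positive. The last assertion is the Poincar\'e lemma.
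\end{proof}

\begin{example}
The radial map $x|x|^{-\beta}$, $\beta<1$, has derivative $|x|^{-\beta}(I-\beta\,e\otimes e)$, where $e=x/|x|$. Its distortion with respect to the cone metric $|x|^{-2\beta}|dx|^2$ is $\max\{1-\beta,(1-\beta)^{-1}\}$. These are the values in Corollary \ref{least}.
\end{example}

Regard $\R^n$ as a hyperplane in $\R^{n+1}$. A \emph{model weight} is a function on $\R^n$ of the form
\begin{equation}\label{model}
\omega(x)=|x-z|^{-a}\prod_{j=1}^N|x-p_j|^{b\nu_j},
\end{equation}
where $z\in\R^{n+1}$, the points $p_j\in\R^n$ are distinct, $\nu_j>0$ and $\sum\nu_j=1$. Allowing the pole to leave $\R^n$ lets us replace the whole positive part of $\mu$ by one point, with no loss in the constants.

\begin{proposition}\label{red}
Let $a<1$, and let $\K$ be a compact convex set of $n\times n$ matrices. Suppose that for each model weight there is a closed field $A$, jointly measurable in $(x,z)$, with $A\in\omega\K$ a.e. Then there is a closed field with $A\in e^w\K$ a.e.
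\end{proposition}

\begin{proof}
First replace the factor $|x-z|^{-a}$ by $\prod_i|x-z_i|^{-a_i}$, where $z_i\in\R^n$, $a_i>0$ and $\sum a_i=a$. (If $a=0$ this step is not needed.) We use Feynman's parameter formula, or Dirichlet average \cite{Ca}:
$$\prod_iq_i^{-a_i/2}=\int\Big(\sum_it_iq_i\Big)^{-a/2}d\pi(t),\qquad q_i>0 .$$
Here $\pi$ is the Dirichlet probability measure with parameters $a_i/2$ on the simplex $\{t_i\geq0,\ \sum t_i=1\}$. To see this, take independent Gamma variables $X_i$ with shapes $a_i/2$. Their sum is independent of $t=X/\sum X_i$, so both sides equal $\E\exp(\sum(1-q_i)X_i)$. For $q_i=|x-z_i|^2$ we have
$$\sum t_iq_i=|x-z(t)|^2,\qquad z(t)=\Big(\sum t_iz_i,\ \Big(\sum t_i|z_i|^2-\Big|\sum t_iz_i\Big|^2\Big)^{1/2}\Big).$$
So the new weight is the $\pi$-average of model weights. Since $\K$ is convex, the $\pi$-average of their fields has the required property.

For general $\mu$, write $w=\int k(\cdot,y)\,d\mu(y)+C'$ with $k(x,y)=\log\frac{1+|y|}{|x-y|}$. Choose Borel maps $P_l:\R^n\to\R^n$ with finite range that converge pointwise to the identity, and put $w_l=\int k(\cdot,P_ly)\,d\mu(y)+C'$. Each $e^{w_l}$ is a constant multiple of a weight just treated, so there are closed fields $A_l\in e^{w_l}\K$.

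Fix a ball $B$. The map $y\mapsto k(\cdot,y)\in L^1(B)$ is bounded and continuous, so $w_l\to w$ in $L^1(B)$. Moreover $-k(x,y)\leq\log(1+|x|)$, and $e^{2ak(\cdot,y)}$ is bounded in $L^1(B)$ because $2a<n$. By Jensen's inequality $e^{w_l}$ is bounded in $L^2(B)$. Hence, along a subsequence, $e^{w_l}\to e^w$ and $A_l\to A$ weakly in $L^2_{loc}$. The condition $A_l\in e^{w_l}\K$ consists of countably many linear inequalities in $(A_l,e^{w_l})$, and these pass to the limit.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a model weight $\omega$. Let $G$ be a standard Gaussian vector in $\R^{n+1}$, and write $G_e=G\cdot e$. For a unit vector $e$ put
$$m_p=\E|G_e|^p=\frac{2^{p/2}}{\sqrt\pi}\Gamma\Big(\frac{1+p}2\Big)\quad(p>-1),\qquad \kappa=\E\log|G_e|=-\frac{\gamma+\log2}2 .$$
Then $m_{p+2}=(1+p)m_p$ and $\Lambda(b)=m_be^{-b\kappa}$. The function $\log\Lambda(b)$ vanishes at $0$ together with its derivative. Its second derivative is $\sum_{k\geq0}(2k+1+b)^{-2}\leq\pi^2/8$. This proves the bound $\Lambda(b)\leq e^{\pi^2b^2/16}$ stated in the introduction.

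For $x\in\R^n$ different from $z$ and the $p_j$, put
$$e_0=\frac{x-z}{|x-z|},\qquad e_j=\frac{x-p_j}{|x-p_j|},\qquad G_j=G\cdot e_j,\qquad
W=\frac{|G_0|^{-a}\prod_{j\geq1}|G_j|^{b\nu_j}}{m_{-a}m_b}.$$
The construction rests on the identity
\begin{equation}\label{key}
m_{-a}m_b\,\omega(x)\,W=|G\cdot x-G\cdot z|^{-a}\prod_j|G\cdot x-G\cdot p_j|^{b\nu_j},
\end{equation}
whose right side depends on $x$ only through $G\cdot x$.

\begin{lemma}\label{closed}
Let $Y(G,t)\in\R^{n+1}$ be measurable, with $|Y|\leq C(1+|G|)$. Then the upper left $n\times n$ block of
$$\omega(x)\,\E\big[W\,Y(G,G\cdot x)\otimes G\big]$$
is a closed field.
\end{lemma}

\begin{proof}
For fixed $G$, identity (\ref{key}) shows that each row of the block has the form $h(G\cdot x)\nabla_x(G\cdot x)$ with $h$ locally integrable. Such a row is a gradient. Since $a<1$, H\"older's inequality gives $\E[W(1+|G|^2)]\leq C$ uniformly in $x$. As $\omega$ is locally integrable, Fubini's theorem applies.
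\end{proof}

We will use a standard correlation inequality. If $\varphi$ is an increasing function of $|t|$, then the conditional expectation $\E[\varphi(G_{e'})\,|\,G_e]$ is an increasing function of $|G_e|$. So by Chebyshev's association inequality,
\begin{equation}\label{ass}
\E[\varphi(G_{e'})\psi(G_e)]\geq\E\varphi(G_{e'})\,\E\psi(G_e)
\end{equation}
if $\psi$ also increases with $|t|$. The inequality is reversed if $\psi$ decreases with $|t|$.

\begin{lemma}\label{gauss}
For every unit vector $\xi\in\R^{n+1}$,
$$\frac{1-a}{\Lambda}\leq\E[WG_\xi^2]\leq1+b .$$
\end{lemma}

\begin{proof}
By the arithmetic-geometric mean inequality,
$$G_\xi^2\prod_{j\geq1}|G_j|^{b\nu_j}\leq\frac2{2+b}|G_\xi|^{2+b}+\frac b{2+b}\sum_{j\geq1}\nu_j|G_j|^{2+b}.$$
Multiply by $|G_0|^{-a}$ and apply the reversed form of (\ref{ass}). The expectation is at most $m_{-a}m_{2+b}=(1+b)m_{-a}m_b$, which is the upper bound.

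For the lower bound, let $\E'$ denote expectation with respect to the probability density $|G_\xi|^{2-a}/m_{2-a}$. Then
$$\E[WG_\xi^2]=\frac{1-a}{m_b}\,\E'\Psi,\qquad \Psi=\Big|\frac{G_\xi}{G_0}\Big|^{a}\prod_{j\geq1}|G_j|^{b\nu_j}.$$
By (\ref{ass}), $\E'\log|G_j|\geq\kappa$. By Jensen's inequality,
$$(2-a)\,\E'\log|G_0/G_\xi|\leq\log\E'|G_0/G_\xi|^{2-a}=0 .$$
Hence $\E'\log\Psi\geq b\kappa$, and $\E'\Psi\geq e^{b\kappa}=m_b/\Lambda(b)$.

It remains to obtain the second term in the definition of $\Lambda$. The function $\Psi$ is homogeneous of degree $b$, and $|G|$ and $G/|G|$ are independent under $\E'$. Applying Jensen's inequality only in the angular variable, we get
$$\E'\Psi\geq\E'|G|^b\cdot\exp\big(b\kappa-b\,\E'\log|G|\big).$$
Here $\E'|G|^b\geq\E'|G_\xi|^b\geq m_b$, $\E'|G|^2=n+3-a$, and $e^{-2\kappa}<4$. Therefore $\E'\Psi\geq m_b(4n+12)^{-b/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
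Let $A$ be the $n\times n$ block of $\Lambda\,\omega\,\E[W\,G\otimes G]$. It is closed by Lemma \ref{closed}. By Lemma \ref{gauss} it lies in $\omega\K$, where $\K$ is the set of symmetric matrices with eigenvalues in $[1-a,(1+b)\Lambda]$. Proposition \ref{red} and Lemma \ref{bilip} give the theorem, except for its last sentence.

If $b=0$, then $\E[W\,G\otimes G]=I-a\,e_0\otimes e_0$. So we may use the smaller convex set $\K=\{I-T:\ T=T^t\geq0,\ \operatorname{tr}T\leq a\}$. On this set $1-a\leq\det\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wang}]
We follow the decomposition used in \cite{W1}. Put $\alpha^+=\max\{\alpha,0\}$, and choose a ball $B$ with $|\mu|(\R^n\setminus B)<(1-\alpha^+)/2$. Define $\tilde\mu$ by replacing $\mu|_B$ with the constant density on $B$ that has the same integral. Then $\tilde\mu^+(\R^n)<1$. The measure $\mu-\tilde\mu$ has bounded density, compact support and integral zero, so its potential is bounded. Now apply Theorem \ref{main} to the metric defined by $\tilde\mu$.
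\end{proof}

\section{Proof of Theorem \ref{exact}}

We keep the notation of section 3. We may assume $0<b\leq1/2$, and $a\leq a_1$. Constants $c,C$ depend only on $a_1$. For a unit vector $\xi\in\R^{n+1}$ write $\xi_j=\xi\cdot e_j$.

The matrix $S=\E[W\,G\otimes G]$ satisfies the upper bound we want, and it misses the lower bound by $O(b^2)$. We will repair this by adding a nonsymmetric term, carried by the hyperplanes that separate two of the points $p_j$. We first compare $S$ with the matrices
$$S_j=\E[W_j\,G\otimes G],\qquad W_j=\frac{|G_0|^{-a}|G_j|^b}{m_{-a}m_b}\qquad(j\geq1).$$

\begin{lemma}\label{two}
If $b$ is small enough in terms of $a_1$, then
$$1-a+c\big[a(1-\xi_0^2)+b\,\xi_j^2\big]\leq\xi\cdot S_j\xi\leq1+b-c\big[a\,\xi_0^2+b(1-\xi_j^2)\big].$$
\end{lemma}

\begin{proof}
We need three facts.

i) For unit vectors $e,e'$ and $p,q>-1$ with $p+q>-1$, the classical formula for Gaussian absolute moments \cite{Na} reads
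$$\E|G_e|^p|G_{e'}|^q=m_pm_q\,F_{p,q}\big((e\cdot e')^2\big),\qquad F_{p,q}(t)={}_2F_1\big(-\tfrac p2,-\tfrac q2;\tfrac12;t\big).$$
(It follows from the Hermite expansion and analytic continuation in $p,q$.) For $F=F_{2-a,b}$ we have $F'(t)=\frac{(2-a)b}2\,{}_2F_1(\frac a2,1-\frac b2;\frac32;t)$. The last series lies between $1$ and ${}_2F_1(\frac{a_1}2,1;\frac32;1)<\infty$. Hence $b/2\leq F'\leq Cb$ on $[0,1]$.

The function $\tilde F=F_{-a,2+b}$ is convex, since its Taylor coefficients of order at least two are nonnegative. By (\ref{ass}),
$$\tilde F(1)=\frac{1+b-a}{1+b}\cdot\frac{m_{b-a}}{m_{-a}m_b}\leq1-\frac a2 .$$
Hence $\tilde F(t)\leq1-at/2$ on $[0,1]$.

ii) For $X,Y>0$, Bernoulli's inequality gives the following refinements of Young's inequality (compare \cite{KiM}):
\begin{align}
X^{2+2\delta}Y^{-2\delta}&\geq X^2+\delta(X^2-Y^2)+\delta(X-Y)^2,&&\delta\geq0,\label{y1}\\
X^{2-2\delta}Y^{2\delta}&\leq X^2-\delta(X^2-Y^2)-\delta(X-Y)^2,&&0\leq\delta\leq1/2.\label{y2}
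\end{align}

iii) For unit vectors $e,e',e''$, $-1<p\leq1/2$ and $1/2\leq r\leq2$,
\begin{equation}\label{defect}
\E\big[|G_{e''}|^p(|G_e|^r-|G_{e'}|^r)^2\big]\geq c\,\big(1-(e\cdot e')^2\big).
\end{equation}
Indeed $G_{e+e'}$ and $G_{e-e'}$ are independent, so $\E|G_e^2-G_{e'}^2|=\frac4\pi(1-(e\cdot e')^2)^{1/2}$. Also
$$|G_e^2-G_{e'}^2|\leq4\,\big||G_e|^r-|G_{e'}|^r\big|\,\max\{|G_e|,|G_{e'}|\}^{2-r},$$
and (\ref{defect}) follows from the Cauchy--Schwarz inequality.

Now put $\rho=e_0\cdot e_j$ and $s^2=1-\xi_0^2$, $s\geq0$. Apply (\ref{y1}) with $X=|G_\xi|^{1-a/2}$, $Y=|G_0|^{1-a/2}$ and $\delta=a/(2-a)$, multiply by $|G_j|^b$, and take expectations. This gives
$$\xi\cdot S_j\xi\geq(1-a)\big[F(\xi_j^2)+\delta\big(F(\xi_j^2)-F(\rho^2)\big)\big]+cas^2 .$$
Since $|\xi_j^2-\rho^2|\leq Cs(|\xi_j|+s)$, the right side is at least
$$1-a+cb\,\xi_j^2+cas^2-Cab\,s(|\xi_j|+s).$$
As $b\,s|\xi_j|\leq b^{1/2}(s^2+b\xi_j^2)$, the last term is absorbed when $b$ is small.

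Next apply (\ref{y2}) with $X=|G_\xi|^{1+b/2}$, $Y=|G_j|^{1+b/2}$ and $\delta=b/(2+b)$, and multiply by $|G_0|^{-a}$. This gives
$$\xi\cdot S_j\xi\leq(1+b)\big[(1-\delta)\tilde F(\xi_0^2)+\delta\tilde F(\rho^2)\big]-cb(1-\xi_j^2),$$
and the upper bound follows from i).
\end{proof}

For $j,k\geq1$ put
$$\ell_{jk}=\log|G_j/G_k|,\qquad \Delta_{jk}=\E\big[WG_\xi^2\,\ell_{jk}^2\,e^{b|\ell_{jk}|}\big].$$
By convexity of the exponential and the antisymmetry of $\ell_{jk}$,
$$1\leq\frac{\sum_j\nu_jW_j}W=\sum_j\nu_j\exp\Big(b\sum_k\nu_k\ell_{jk}\Big)\leq\sum_{j,k}\nu_j\nu_k\cosh(b\,\ell_{jk}).$$
Therefore
\begin{equation}\label{deficit}
0\leq\sum_j\nu_j\,\xi\cdot S_j\xi-\xi\cdot S\xi\leq b^2\sum_{j,k}\nu_j\nu_k\Delta_{jk}.
\end{equation}

We now define the correction. The ratio $m_{p+1}/m_p$ is strictly increasing in $p$, so we can fix $\lambda$ with
\begin{equation}\label{lambda}
\frac1{m_1}=\frac{m_2}{m_1}<\lambda<\frac{m_{3-a_1}}{m_{2-a_1}} .
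\end{equation}
Put $B_{jj}=0$, and for $j\neq k$ put
$$v_{jk}=\frac{p_k-p_j}{|p_k-p_j|},\qquad
B_{jk}=\E\Big[W\,\mathbf 1_{\{G_jG_k<0\}}\big(G-\lambda\sgn(G_j)\,v_{jk}\big)\otimes G\Big].$$
Note that $v_{jk}=r_je_j-r_ke_k$ with $r_j,r_k>0$. The slack in Lemma \ref{two} will be measured by
$$L_{jk}=\xi_j^2+\xi_k^2+a(1-\xi_0^2),\qquad U_{jk}=(1-\xi_j^2)+(1-\xi_k^2)+a\,\xi_0^2 .$$

\begin{proposition}\label{pair}
There are positive constants $K,C,\epsilon_0,b_2$, depending only on $a_1$, such that for $b\leq b_2$ and all unit vectors $\xi$,
\begin{align}
K\,\xi\cdot B_{jk}\xi-\Delta_{jk}&\geq-CL_{jk},\label{p1}\\
\xi\cdot B_{jk}\xi+\epsilon_0|B_{jk}\xi|^2&\leq CU_{jk}.\label{p2}
\end{align}
\end{proposition}

\begin{proof}
We drop the subscript $jk$. Let $\theta$ be the angle between $e_j$ and $e_k$. If $\theta=0$, then $B=0$ and $\Delta=0$. So assume $\theta>0$.

\emph{Step 1: integrability.} Let $X_0,\dots,X_N$ be random variables whose densities and moments of order $1/2$ are bounded by an absolute constant. Then $|X_0|^{-a}$ is bounded in $L^r$ for $r=2/(1+a_1)>1$. By Jensen's inequality, $\E\exp(\frac12|\sum_{i\geq1}\nu_i\log|X_i||)\leq C$. Hence, for each $p<\infty$,
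\begin{equation}\label{unif}
\prod_{i\geq1}|X_i|^{b\nu_i}\to1\quad\mbox{in }L^p\quad\mbox{as }b\to0,
\end{equation}
uniformly in all the data. These bounds supply the uniform integrability for all limits taken below. With $X_i=G_i$ and H\"older's inequality, they show that $\|B\|+\Delta\leq C$ for small $b$.

\emph{Step 2: small angles.} Suppose $\theta\leq\pi/4$, and put $t=\tan\theta$. Write
$$e_k=\cos\theta\,e_j+\sin\theta\,\tau,\qquad G=tT\,e_j+G^\perp,$$
where $\tau$ is a unit vector and $\tau,G^\perp$ are orthogonal to $e_j$. Then $G_k=\sin\theta\,(T+G_\tau)$. So the event $E=\{G_jG_k<0\}$ says that $T$ lies between $0$ and $-G_\tau$, and $-\ell=\log\cos\theta+\log|1+G_\tau/T|$.

Let $\E^*$ denote expectation when $T$ is a standard Cauchy variable independent of $G^\perp$. Then
$$\E[\,\cdot\,]=t\,\E^*[\chi\,\cdot\,],\qquad\chi=\sqrt{\pi/2}\,(1+T^2)e^{-t^2T^2/2}.$$
For $i\geq0$ let $s_i\in[t,1]$ be given by $s_i^2=t^2(e_i\cdot e_j)^2+1-(e_i\cdot e_j)^2$. The variable $X_i=G_i/s_i$ has the form $\beta_1T+\beta_2Z$, with $Z$ standard normal, independent of $T$, and $\beta_1^2+\beta_2^2=1$. So Step 1 applies under $\E^*$. We have
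$$W=\bar W\,W^*,\qquad \bar W=s_0^{-a}\prod_{i\geq1}s_i^{b\nu_i}\leq s_0^{-a},\qquad W^*=\frac{|X_0|^{-a}\prod_{i\geq1}|X_i|^{b\nu_i}}{m_{-a}m_b}.$$
For small $b$, both $W^*$ and $W^*e^{b|\ell|}$ are bounded in $L^{r'}(\E^*)$ for some fixed $r'>1$.

On $E$ we have $|T|\leq|G_\tau|$, so $\chi\mathbf 1_E$ is bounded in every $L^p(\E^*)$. The same is true of $\chi G_\xi^2\ell^2$. To see this, note that
$$\chi G_\xi^2\leq C\big(1+(G^\perp\cdot\xi)^2\big)(1+T^2)e^{-t^2T^2/4},\qquad (1+T^2)e^{-t^2T^2/4}\log^2\cos\theta\leq C .$$
Further, $(1+T^2)\log^2|1+G_\tau/T|$ is at most $8G_\tau^2$ if $|T|\geq1+2|G_\tau|$. Otherwise it is at most $C(1+G_\tau^2)(\log|T+G_\tau|-\log|T|)^2$. H\"older's inequality now gives
\begin{equation}\label{Dsmall}
\Delta\leq Ct\,\bar W .
\end{equation}

\emph{Step 3: proof of (\ref{p1}).} Suppose no constants work. Then for each integer $M$ there is a configuration, in some dimension, with $b\leq1/M$ and
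$$M\,\xi\cdot B\xi-\Delta<-M^2L .$$
By Step 1, $L\to0$. We will get a contradiction by showing that, along a subsequence, $\Delta$ is at most a fixed multiple of $\xi\cdot B\xi$.

Rotate $e_0,e_j,e_k,\xi$ into a fixed $\R^4$. Passing to a subsequence, we may assume that these vectors converge, as do $v$, $\theta$ and $a$. The remaining vectors $e_i$ play no role in the limit, by (\ref{unif}). We denote the limits by the same letters. In the limit $\xi\perp e_j,e_k$, and either $a=0$ or $e_0=\pm\xi$.

Suppose the limit of $\theta$ is positive. Since $1=|v|\geq(r_j+r_k)\sin(\theta/2)$, we have $v\cdot\xi\to0$. Hence
$$\xi\cdot B\xi\to m_{-a}^{-1}\,\E\big[\mathbf 1_E|G_\xi|^{2-a}\big]>0,$$
while $\Delta\leq C$.

Suppose $\theta\to0$. We may take $e_j$ and $\tau$ to be fixed. Under $\E^*$ we have $W^*\to|G_\xi|^{-a}/m_{-a}$ in probability: this is clear if $a\to0$, and otherwise $e_0\to\pm\xi$ and $s_0\to1$. Integrating $T$ over the interval between $0$ and $-G_\tau$, we find
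$$\frac{\xi\cdot B\xi}{t\,\bar W}\to\frac{\mathcal I+\lambda\,(v\cdot\xi)\,\E\big[|G_\xi|^{-a}G_\xi G_\tau\big]}{\sqrt{2\pi}\,m_{-a}},\qquad \mathcal I=\E\big[|G_\tau||G_\xi|^{2-a}\big]>0 .$$
Conditioning on $G_\xi$ gives $\E[|G_\xi|^{-a}G_\xi G_\tau]=(\tau\cdot\xi)m_{2-a}$ and $\mathcal I\geq|\tau\cdot\xi|\,m_{3-a}$. So the numerator is at least $\mathcal I\,(1-\lambda m_{2-a}/m_{3-a})$, which is positive by (\ref{lambda}). Together with (\ref{Dsmall}) this proves (\ref{p1}).

\emph{Step 4: proof of (\ref{p2}).} If no constants work, there are configurations with $b\leq1/M$ and
$$\xi\cdot B\xi+|B\xi|^2/M>MU .$$
Then $U\to0$. Pass to a subsequence as in Step 3. In the limit $\xi=\pm e_j=\pm e_k$, so $\theta$ tends to $0$ or $\pi$.

Suppose $\theta\to\pi$. Then $v\to e_j$ and $\mathbf 1_E\to1$. In the limit either $a=0$ or $e_0\perp e_j$. Hence
$$\xi\cdot B\xi\to\E\big[G_j^2-\lambda|G_j|\big]=1-\lambda m_1<0,$$
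which is a contradiction.

Suppose $\theta\to0$. Put $q^2=(1-\xi_j^2)+(1-\xi_k^2)\leq U$, $q\geq0$. Then $t\leq Cq$. On $E$ we have $|G_\xi|\leq t|G_\tau|+|G^\perp\cdot\xi|$, and the right side has $L^p$ norm at most $C_pq$. Testing $B\xi$ against unit vectors and using Step 2, we get
$$|B\xi|\leq Ct\,\bar Wq\leq Ct\,s_0^{-a}q .$$
If $\xi_0^2\leq1/2$, then $s_0\geq1/2$ for small $q$, and $|B\xi|\leq Cq^2$. If $\xi_0^2>1/2$, we use $s_0\geq t$ to get $|B\xi|\leq Cq^{2-a}\leq C(q^2+a)$. In both cases $|B\xi|\leq CU$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Put $\epsilon=Kb^2$, and let $B,L,U$ now denote the averages of $B_{jk},L_{jk},U_{jk}$ with the weights $\nu_j\nu_k$. The sign of $G_j$ depends on $x$ only through $G\cdot x$. So by Lemma \ref{closed}, the $n\times n$ block of $\omega\,(S+\epsilon B)$ is closed.

By (\ref{deficit}), Lemma \ref{two} and (\ref{p1}),
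$$\xi\cdot(S+\epsilon B)\xi\geq1-a+(cb-Cb^2)L\geq1-a$$
when $b$ is small.

For the norm, put $R=(1+b)I-S$. By (\ref{deficit}) and Lemma \ref{two}, $0\leq R\leq(1+b)I$ and $\xi\cdot R\xi\geq cb\,U$. Therefore
\begin{align*}
|S\xi|^2&\leq(1+b)^2-(1+b)\,\xi\cdot R\xi,\\
2\epsilon\,S\xi\cdot B\xi&\leq2\epsilon(1+b)\,\xi\cdot B\xi+\tfrac12|R\xi|^2+2\epsilon^2|B\xi|^2,\\
|R\xi|^2&\leq(1+b)\,\xi\cdot R\xi .
\end{align*}
Combining these, we obtain
$$|(S+\epsilon B)\xi|^2\leq(1+b)^2+(1+b)\Big[-\tfrac12\,\xi\cdot R\xi+2\epsilon\,\xi\cdot B\xi+3\epsilon^2|B\xi|^2\Big].$$
If $3\epsilon\leq2\epsilon_0$, then (\ref{p2}) and convexity bound the bracket by $(-cb+Cb^2)U$. This is nonpositive for small $b$.

Both estimates pass to the $n\times n$ block. So the hypothesis of Proposition \ref{red} holds for the compact convex set
$$\K=\{A:\ \xi\cdot A\xi\geq(1-a)|\xi|^2\mbox{ for all }\xi,\ \|A\|\leq1+b\}.$$
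Lemma \ref{bilip} completes the proof.
\end{proof}

\section{Proof of optimality}

\begin{proof}[Proof of Corollary \ref{least}]
The upper bounds are given by Theorems \ref{main} and \ref{exact}. We show that if $a<1$, every homeomorphism $f:(\R^n,g)\to\R^n$ of distortion $D$ satisfies $1/D\leq1-\alpha\leq D$.

For $r>1$ write
$$w(x)=w_r+\int\log\frac{r+|y|}{|x-y|}\,d\mu(y),\qquad w_r=C'+\int\log\frac{1+|y|}{r+|y|}\,d\mu(y).$$
By dominated convergence, $w_r/\log r\to-\alpha$ as $r\to\infty$. For $x\in B(0,r)$ we have $\frac{r+|y|}{|x-y|}\geq1$. The averages over $B(0,r)$ of the logarithm of this ratio, and of its $na$-th power, are bounded independently of $r$ and $y$. By Jensen's inequality, the average of $e^{n(w-w_r)}$ over $B(0,r)$ lies between two positive constants. Since $J_f$ is comparable to $e^{nw}$ in absolute value,
\begin{equation}\label{vol}
|f(B(0,r))|=r^{n(1-\alpha)+o(1)} .
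\end{equation}

On the other hand, $f$ is quasiconformal with inner and outer dilatations at most $D^{n-1}$. Such a map is locally H\"older continuous with exponent $1/D$ (\cite{Ge}; see also \cite[Chap.~III]{Ri}). Normalize $f(0)=0$, and apply this at the origin to the conjugates of $f$ and $f^{-1}$ by the inversion in the unit sphere. We get $C^{-1}|x|^{1/D}\leq|f(x)|\leq C|x|^D$ for large $|x|$. Comparison with (\ref{vol}) proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstr}]
In each part we find a model weight $\omega$ that violates a necessary inequality between integrals over fixed curves. We then replace the point masses by smooth bumps with small disjoint supports. The resulting metrics are smooth and normal, and they are complete because $\alpha<1$. Their conformal factors converge to $\omega$ away from the point masses, and by Jensen's inequality they are at most $C|x-z|^{-a}$ on the curves. So the integrals converge, and the violation persists. We work in a plane $\mathbb C\subset\R^n$.

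i) Suppose $e^wI\leq D^2\Phi\leq De^wI$. Let $\tau$ be the unit tangent of the circle $x=e^{i\theta}$, and let $e$ be the unit vector along the imaginary axis. Put $u=e\cdot\tau=\cos\theta$. If $\Phi$ is smooth, then $\int e\cdot D^2\Phi\,\tau\,d\theta=0$. Hence $D^2\Phi(e-\tau,e-\tau)$ and $D^2\Phi(e+\tau,e+\tau)$ have the same integral. Since $|e\pm\tau|^2=2(1\pm u)$,
\begin{equation}\label{circle}
\int e^w(1-u)\,d\theta\leq D\int e^w(1+u)\,d\theta .
\end{equation}
By mollification (\ref{circle}) holds for nonsmooth $\Phi$ as well.

Place the mass $a$ at $z=-1$. Place the mass $-b/2$ at each of the two points of the circle where $u=u_0=1-\eta$. On the circle, up to a constant factor,
$$\omega=|u_0-u|^{b/2}(1+u)^{-a/2}.$$
The function $\omega\sin\theta$ is absolutely continuous on $[0,\pi]$ and vanishes at both ends. Integrating its derivative gives
$$(1-a)\int_0^\pi\omega\,(1-u)\,d\theta=(1+b)\int_0^\pi\omega\,(1+u)\,d\theta+b\,\eta\,J,\qquad J=\int_0^\pi\omega\,\frac{1+u}{u_0-u}\,d\theta .$$
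The substitution $u=1-\eta t$ gives
$$\eta^{(1-b)/2}J=\int_0^{2/\eta}\sgn(t-1)\,|t-1|^{b/2-1}\,t^{-1/2}\,(2-\eta t)^{(1-a)/2}\,dt .$$
Let $\eta\to0$, using monotone convergence on $(0,1)$ and on $(1,\infty)$. After the change $t\mapsto1/t$ on the second interval, the limit is
$$2^{(1-a)/2}\int_0^1(1-t)^{b/2-1}\,t^{-1/2}\,(t^{-b/2}-1)\,dt\in(0,+\infty].$$
So $J>0$ for small $\eta$, and (\ref{circle}) fails for $D=(1+b)/(1-a)$.

ii) Place the mass $-b/3$ at each cube root of unity, so that $\omega(\zeta)=|\zeta^3-1|^{b/3}$ on $\mathbb C$. Let $p=e^{2\pi i/3}$. By (\ref{seg}) and the upper bound on $Df$,
$$\int_{[p,\bar p]}e^wds\leq|f(p)-f(\bar p)|\leq D\int_{[p,0]\cup[0,\bar p]}e^wds .$$
On $[p,0]\cup[0,\bar p]$ we have $\omega\leq1$, so the integral of $\omega$ there is less than $2$. At the points $\zeta=-\frac12+it$ of $[p,\bar p]$ with $|t|\leq\frac1{10}$,
$$|\zeta^3-1|=|\zeta-1|\,\big(\tfrac34-t^2\big)\geq1.11>e^{1/10}.$$
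So the integral of $\omega$ over $[p,\bar p]$ exceeds $\frac15e^{b/30}$. Hence $D\geq\frac1{10}e^{b/30}$.
\end{proof}

\end{document}
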